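\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Harmonic maps into the two-sphere]{Harmonic maps from three-manifolds into the two-sphere concentrating on closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the harmonic map equation
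\[
\Delta_g u+|\nabla u|^2u=0,\qquad u:M\to S^2,
\]
on a closed Riemannian three-manifold. The general existence theory does not apply to this target, because min-max sequences can lose their energy along geodesics. We prove that for a $C^\infty$-generic metric either all closed geodesics are hyperbolic, or there are smooth solutions of arbitrarily large energy. In particular, infinitely many solutions exist for a generic $1/4$-pinched metric on $S^3$, and for a generic metric of positive Ricci curvature on any other closed three-manifold. Our solutions consist of a bubble and an anti-bubble of size $e^{-c/\delta^2}$, carried by two closed curves at distance $\delta$.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed, connected Riemannian manifold of dimension three. We are concerned with the critical points of the Dirichlet energy
\[
E(u)=\frac12\int_M|\nabla u|^2,\qquad u:M\to S^2\subset\R^3,
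\]
that is, with the solutions of
\begin{equation}\label{eq}
\Delta_g u+|\nabla u|^2u=0\quad\text{on }M.
\end{equation}
The basic question is whether \eqref{eq} has a non-constant smooth solution.

If $b_1(M)>0$, a harmonic $1$-form with integer periods gives a solution with values in a great circle. Otherwise the classical methods give no answer. The heat flow of Eells and Sampson \cite{ES} needs a target of non-positive curvature, and the method of Sacks and Uhlenbeck \cite{SU} needs a two-dimensional domain. Minimization fails as well: on $S^3$ the infimum of $E$ is zero in every homotopy class \cite{Wh}. Solutions are known for metrics with symmetries, the model being the Hopf fibration, see \cite{ER}. Eells and Ferreira \cite{EF} showed that every homotopy class contains a map which is harmonic after a conformal change of the metric, but this change is not small.

The most general existence theorem is due to Karpukhin and Stern \cite{KS}. By a min-max method they obtain non-constant stationary harmonic maps from any closed manifold of dimension at least three into any closed non-aspherical target without stable minimal two-spheres. This covers $S^m$ for $m\ge3$ and leaves out $S^2$. For this target the energy may concentrate on a set of codimension two, as in the blow-up analysis of Lin \cite{Lin}, and the limit map may be constant.

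In this paper we use this concentration to construct solutions. We call a smooth solution $u$ \emph{non-degenerate} if $du$ has rank two somewhere and the only Jacobi fields along $u$ are the rotations $e\times u$, $e\in\R^3$. A closed geodesic is \emph{hyperbolic} if its linearized Poincar\'e map has no eigenvalue of modulus one. Our main result is the following.

\begin{theorem}\label{main}
Let $M$ be a closed three-manifold. There is a residual set $\mathcal G$ in the space of smooth metrics on $M$, with the $C^\infty$ topology, with the following property. If $g\in\mathcal G$ has a closed geodesic which is not hyperbolic, then \eqref{eq} has smooth non-degenerate solutions of arbitrarily large energy.
\end{theorem}

\begin{corollary}\label{cor}
Equation \eqref{eq} has smooth non-degenerate solutions of arbitrarily large energy
\begin{itemize}
\item[(i)] for a $C^\infty$-generic metric with $\Ric>0$, if $M$ is not simply connected;
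\item[(ii)] for a $C^\infty$-generic strictly $1/4$-pinched metric on $S^3$.
\end{itemize}
Moreover, for every $M$ and $0<\alpha<1$, the smooth metrics admitting a non-degenerate solution form an open and dense set in the $C^{1,\alpha}$ topology.
\end{corollary}

To our knowledge, the existence of a single non-constant solution was open in cases (i) and (ii), even among metrics close to a round one. We do not settle the question for every metric. Theorem \ref{main} says nothing about metrics outside $\mathcal G$ or metrics whose closed geodesics are all hyperbolic, and it does not prescribe the homotopy class.

Theorem \ref{main} follows from a concentration result. We say that a closed geodesic $\gamma$ is \emph{admissible} if
\begin{itemize}
\item[(H)] $\gamma$ is embedded, its normal bundle is orientable, and it has a periodic normal Jacobi field $Y$ without zeros.
\end{itemize}

\begin{theorem}\label{conc}
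Let $\gamma$ be an admissible closed geodesic of $(M,g)$. Then there are smooth metrics $g_i\to g$ in $C^\infty$ and smooth non-degenerate harmonic maps $u_i:(M,g_i)\to S^2$ such that
\[
\tfrac12|\nabla u_i|^2\,d\mathrm{vol}_{g_i}\rightharpoonup 8\pi\,\mathcal H^1|_\gamma .
\]
\end{theorem}

A non-hyperbolic geodesic produces long admissible ones after a small perturbation, and non-degenerate solutions persist for nearby metrics. Theorem \ref{main} then follows by a Baire argument.

To prove Theorem \ref{conc} we split $\gamma$ along $Y$ into two geodesics at distance of order $\delta$. We place a holomorphic bubble in the normal planes of one and an anti-holomorphic bubble in those of the other. A bubble of size $\eps$ has a dilation parameter, and the equation for this parameter carries the large factor $\log(1/\eps)$. We balance this factor against the interaction of the two bubbles, which is of order $\delta^{-2}$. Thus $\eps$ is smaller than any power of $\delta$.

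Several ingredients come from earlier work. We improve an approximation by solving linear problems in the normal planes, as Badran and del Pino \cite{BdP} do for Ginzburg--Landau vortices along a minimal submanifold of codimension two. As in \cite{TW,BdP}, one solvability condition is recovered from an invariance of the energy. Gluing along a submanifold in the presence of dilations was studied by Brendle \cite{Br} for Yang--Mills connections. The logarithmic behaviour of the dilation mode is central in the work of D\'avila, del Pino and Wei \cite{DdPW} on the harmonic map flow. The interaction of holomorphic and anti-holomorphic bubbles was estimated by Topping \cite{To}. Finally, we remove the last error by a small change of the metric, a device used for minimal hypersurfaces by Simon \cite{Si}. Because of this step we never invert the full linearized operator.

\subsection{The role of the metric in the equation}\label{role}
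In dimension three a metric is equivalent to the positive symmetric tensor density $\sigma^{ij}=\sqrt{\det g}\,g^{ij}$, since $g=(\det\sigma)\sigma^{-1}$. Equation \eqref{eq} is the conservation law
\begin{equation}\label{current}
\partial_i(\sigma^{ij}\,u\times\partial_ju)=0,
\end{equation}
which is linear in $\sigma$. We use two charts on $S^2\subset\C\times\R$, both depending on $\eps>0$.

Let $\Pi(\zeta)=(2\zeta,1-|\zeta|^2)/(1+|\zeta|^2)$. The map $u=\Pi(\eps/V)$ is harmonic if and only if
\begin{equation}\label{P}
P(V):=\Delta_gV-\frac{2\bar V}{\eps^2+|V|^2}\langle\nabla V,\nabla V\rangle=0.
\end{equation}
Here $\langle\cdot,\cdot\rangle$ is the complex bilinear extension of the metric. Where $V\ne0$ we have
\begin{equation}\label{P2}
P(V)=-V^2\Delta_g(1/V)+\frac{2\eps^2\langle\nabla V,\nabla V\rangle}{V(\eps^2+|V|^2)}.
\end{equation}

In the upper hemisphere we also write
\begin{equation}\label{gnom}
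u=\frac{(2\eps v,1)}{\sqrt{1+4\eps^2|v|^2}},\qquad \hat\sigma=\frac{\sigma}{1+4\eps^2|v|^2}.
\end{equation}
The map $\Pi(\eps w)$ corresponds to $v=w/(1-\eps^2|w|^2)$. In this chart
\begin{equation}\label{current2}
\sigma^{ij}\,u\times\partial_ju=\hat\sigma^{ij}\big(2\eps i\,\partial_jv,\ 4\eps^2\im(\bar v\,\partial_jv)\big),
\end{equation}
so \eqref{current} is equivalent to $\partial_i(\hat\sigma^{ij}\partial_jv)=0$. In particular, every complex harmonic function gives a harmonic map for a conformal metric.

We will also use two standard facts about a conformal change $e^{2\psi}g$. We denote by $R$ the curvature endomorphism of the normal bundle of a geodesic, so that the Jacobi equation is $Y''+RY=0$.
\begin{itemize}
\item[(C1)] A curve with curvature vector $\mathbf k$ becomes a geodesic if the normal part of $\nabla\psi$ along it is $\mathbf k$.
\item[(C2)] Suppose that $\psi=-\frac12B(z,z)$ near a geodesic, where $z$ is the normal coordinate and $B$ is a symmetric form on the normal bundle. Then the geodesic, its arc length and its normal connection are unchanged, and $R$ becomes $R+B$.
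\end{itemize}
Throughout, $\chi$ is a smooth cut-off function with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

\section{The first approximation}

\subsection{The operators in coordinates}
Let $\gamma$ be an embedded closed geodesic with oriented normal bundle. We use Fermi coordinates $(s,z)$, $z=re^{i\theta}\in\C$, relative to a parallel frame. A section $a$ of the normal bundle is a complex function of $s$ which, after one turn, is multiplied by the same holonomy factor as $z$. Thus $a/z$ and $a\bar z$ are well-defined functions near $\gamma$.

We write
\[
Rz=qz+\tilde q\bar z,\qquad q=\tfrac12\Ric(\gamma',\gamma'),
\]
and let $\kappa(s)$ be the sectional curvature of the normal plane. The metric is
\[
(1-R(z,z))\,ds^2+dr^2+r^2\big(1-\tfrac13\kappa r^2\big)d\theta^2,
\]
up to terms $O(r^2)$ in the mixed components $ds\,dz$ and $O(r^3)$ in the other Cartesian components. The Taylor expansion of the Laplacian is therefore $\Delta_g=\Delta_z+\DD_0+\DD_1+\cdots$, where $\DD_i$ raises the homogeneity in $z$ by $i$ and
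\[
\DD_0=\partial_s^2-(Rz)\cdot\nabla_z-\tfrac13\kappa\,(r\partial_r-\partial_\theta^2).
\]
In particular
\begin{equation}\label{D0}
\DD_0\Big(\frac az\Big)=\frac{\LL a}{z}+\frac{\tilde qa\bar z}{z^2},\qquad \LL a:=a''+qa .
\end{equation}
If $a$ has no zeros, we also have
\begin{equation}\label{Q}
\Big\langle\nabla\frac za,\nabla\frac za\Big\rangle=z^2\Big(\frac{a'^2}{a^4}-\frac{\kappa}{3a^2}\Big)+O(r^3).
\end{equation}

Far from its core, the bubble $\Pi(\eps a/z)$ is described by a harmonic function with a dipole singularity. The lemmas of this section are proved in Section \ref{lemmas}.

\begin{lemma}\label{dipole}
For each smooth section $a$ there is a harmonic function $W[a]$ on $M\setminus\gamma$, complex linear in $a$, with zero flux through the tori around $\gamma$, such that
\begin{equation}\label{exp}
W[a]=\frac az+h_0+h_1z+h_2\frac{\bar z^2}{z}+\Big(\beta-\frac12\LL a\log r\Big)\bar z+\mathcal E .
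\end{equation}
Here $h_0,h_1,h_2,\beta$ depend only on $s$. Each of their derivatives, each quantity $r^{i-3/2}\partial_s^m\nabla_z^i\mathcal E$, and each derivative of $W[a]$ outside a fixed tube is bounded by $C\|a\|_{C^{m'}}$ for some $m'$. The bounds are uniform in compact smooth families of metrics and geodesics.
\end{lemma}

\subsection{Two nearby geodesics}
From now on $\gamma$ satisfies (H). At main order, the size and phase of the bubbles are given by the next lemma.

\begin{lemma}\label{limit}
After an arbitrarily $C^\infty$-small change of $g$ and $Y$, which preserves the geodesic $\gamma$, its arc length and {\rm(H)}, the following holds. There are $\mu_0>0$ and a section $a_0$ without zeros such that the solutions of
\begin{equation}\label{limiteq}
\LL a=\mu_0\,\bar a/\bar Y^2
\end{equation}
are exactly the real multiples of $a_0$, and
\begin{equation}\label{trans}
I_0:=\re\int_\gamma a_0^2/Y^2\,ds\ne0 .
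\end{equation}
\end{lemma}

We assume that this change has been made. For small $\delta>0$ let $\gamma_1$ be the curve $\exp(\delta Y)$ and let $\gamma_2=\gamma$. Since $Y$ is a Jacobi field, the curvature vector of $\gamma_1$ is $\mathbf k=O(\delta^2)$. In the Fermi coordinates of $\gamma_1$ the curve $\gamma_2$ is $\{z=-\delta Y_\delta\}$, with $Y_\delta=Y+O(\delta)$.

Choose a symmetric $B=O(\delta)$, smooth in $(s,\delta)$, with $\delta BY_\delta=\mathbf k$. Let $\psi$ be the function $\frac12B(z+\delta Y_\delta,z+\delta Y_\delta)$, cut off at a fixed radius. By (C1), both curves are geodesics of $g_\delta=e^{2\psi}g$. The family $g_\delta$ is smooth up to $\delta=0$, where it equals $g$. We denote its density by $\sigma_\delta$, and from now on all operators refer to $g_\delta$.

We orient the normal bundle of $\gamma_1$ like that of $\gamma$, and the normal bundle of $\gamma_2$ in the opposite way. These bundles are identified, smoothly in $\delta$, with the normal bundle of $\gamma$ and with its conjugate. Given sections $a_1,a_2$ without zeros, we set
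\[
w=W_1[a_1]+W_2[a_2],
\]
where $W_j$ is given by Lemma \ref{dipole} for $\gamma_j$. Near $\gamma_j$ the function $w$ has an expansion \eqref{exp}, and we denote its coefficient $\beta$ by $\beta_j$.

In the coordinate $z$ of $\gamma$, the singular parts of $w$ are at main order $a_1/(z-\delta Y)$ and $a_2/\bar z$. We differentiate the second in $\bar z$ at $z=\delta Y$, and the first in $z$ at $z=0$. With the bounds of Lemma \ref{dipole}, this gives
\begin{equation}\label{beta}
\delta^2\beta_1=-\frac{a_2}{\bar Y^2}+O(\delta),\qquad \delta^2\beta_2=-\frac{a_1}{Y^2}+O(\delta).
\end{equation}
The remainders are linear in $(a_1,a_2)$, and each of their $C^m$ norms is at most $C\delta\|(a_1,a_2)\|_{C^{m'}}$.

For a parameter $\mu$ close to $\mu_0$ we put
\[
\Lambda=\frac2{\mu\delta^2},\qquad \eps=e^{-\Lambda}.
\]
On $\gamma_j$ we define
\begin{equation}\label{ej}
e_j=\beta_j+\frac\Lambda2\LL a_j-\NN(a_j),\qquad
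\NN(a)=\frac{1+\log|a|}{2}\,\LL a+\frac{a'^2}{4a}-\frac{\kappa a}{12}.
\end{equation}
As we will see, $e_j$ is the component of the error along the dilations and rotations of the bubble. The next result is proved in Section \ref{secbal}.

\begin{proposition}\label{balance}
Let $N\ge1$. For all small $\delta$ there are a real number $\mu=\mu_0+O(\delta)$ and sections $a_1=a_0+O(\delta)$, $a_2=\bar a_0+O(\delta)$ such that $e_1,e_2=O(\delta^N)$. These estimates hold in every $C^m$ norm. Moreover, if $\Sigma$ is a torus enclosing just one of the curves $\gamma_j$, then
\begin{equation}\label{flux}
\int_\Sigma\partial_\nu w=0,\qquad \im\int_\Sigma\bar w\,\partial_\nu w=0 .
\end{equation}
\end{proposition}

\subsection{The size of the error}
We fix an integer $k\ge2$, which will measure the change of the metric. We take $\mu,a_1,a_2$ from Proposition \ref{balance}, with $N$ to be chosen in terms of $k$. We work near one of the curves $\gamma_j$ and drop the index $j$.

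Let $\varrho=(\eps^2+r^2)^{1/2}$. For a number $\Theta>0$ we write $f=\OO(\Theta\varrho^d)$ if
\[
|\partial_s^m\nabla_z^if|\le C\Lambda^{C'}\,\Theta\,\varrho^{d-i}\qquad\text{for all }m,i\ge0 .
\]
Here $C$ and $C'$ may depend on $m,i,k$ but not on $\delta$, and \emph{the exponent $C'$ does not depend on $N$}. Thus $\delta^{-1}=\OO(1)$, $\log r=\OO(1)$ for $r\ge\eps$, and $\eps^t=\OO(\delta^N)$ for every $t>0$. In a region $r\ge c\delta$ the value of $d$ is irrelevant.

Write $w=a/z+h$. In a tube $T=\{r<c_0\delta\}$ we have $|h|\le C/\delta$ and $|\nabla_zh|\le C(\delta^{-2}+|\log r|)$. Hence
\begin{equation}\label{C1}
|\nabla_z(a/w-z)|\le Cr/\delta\le\tfrac14\quad\text{in }T,
\end{equation}
if $c_0$ is small. For $r\ge\eps$, expansion \eqref{exp} gives
\begin{equation}\label{1w}
\frac1w=V_*+\frac{h_0^2z^3}{a^3}-\frac{z^2}{a^2}\Big[h_1z+h_2\frac{\bar z^2}z+\Big(\beta-\frac12\LL a\log r\Big)\bar z\Big]+\OO(\varrho^{7/2}),
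\end{equation}
where $V_*=z/a-h_0z^2/a^2$. Our first approximation in $T$ is $\Pi(\eps/V_0)$, with
\[
V_0=\chi(r/\eps)\,V_*+\big(1-\chi(r/\eps)\big)\frac1w=V_*+\OO(\varrho^3).
\]

By \eqref{C1} we have $\eps^2+|V_0|^2\asymp\varrho^2$, and $(s,V_0)$ are coordinates on $T$. We fix constants $c_2\ll c_1\ll c_0$ such that
\[
\{r\le2c_2\delta\}\subset\{|V_0|<c_1\delta/2\},\qquad \{|V_0|\le5c_1\delta\}\Subset T,
\]
and we set $\chi_\delta=\chi(r/(c_2\delta))$.

The linearization of \eqref{P} in a normal plane, at $V=z/a$, is
\begin{equation}\label{L}
\mathsf L\phi=\Delta_z\phi-\frac{8\bar z}{\omega}\,\partial_{\bar z}\phi=4\omega^2\,\partial_z\big(\omega^{-2}\partial_{\bar z}\phi\big),\qquad \omega=\eps^2|a|^2+r^2 .
\end{equation}
More precisely, let $V=z/a+\OO(\varrho^2)$ and $\phi=\OO(\Theta\varrho^{d+2})$, with $d\ge0$ and $\Theta\le1$. If $\eps^2+|V+t\phi|^2\ge c\varrho^2$ for $0\le t\le1$, then
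\begin{equation}\label{lin}
P(V+\phi)=P(V)+\mathsf L\phi+\OO(\Theta\varrho^{d+1}).
\end{equation}
To see this, let $\Gamma(V)=2\bar V/(\eps^2+|V|^2)$ and insert in \eqref{P} the estimates
\begin{gather*}
(\Delta_g-\Delta_z)\phi=\OO(\Theta\varrho^{d+2}),\qquad \langle\nabla V,\nabla V\rangle=\OO(\varrho),\\
\Gamma(V)=2a\bar z/\omega+\OO(1),\qquad \Gamma(V+\phi)-\Gamma(V)=\OO(\Theta\varrho^d),\\
2\langle\nabla V,\nabla\phi\rangle+\langle\nabla\phi,\nabla\phi\rangle=4a^{-1}\partial_{\bar z}\phi+\OO(\Theta\varrho^{d+2}).
\end{gather*}

\begin{lemma}\label{error}
We have $P(V_0)=\OO(\eps^2\varrho^{-1})$ in $T$, and
\[
\int_\C\chi_\delta\,\frac{\bar z\,P(V_0)}{\omega^2}\,dA=-\frac{4\pi e}{a^2}+\OO(\eps^{1/4}),
\]
where $e$ is given by \eqref{ej}. In particular this integral is $\OO(\delta^N)$.
\end{lemma}

\section{Proof of the main results}

The first approximation can be corrected to an exact solution near each curve.

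\begin{proposition}\label{inner}
Let $N$ be large in terms of $k$, and let $\delta$ be small. Then there are a smooth function $V=V_0+\OO(\delta^N\varrho^{5/2})$ on $T$, equal to $1/w$ for $r\ge2c_2\delta$, and a smooth density $\sigma_{\rm in}$ on $T'=\{|V|\le2c_1\delta\}$, such that $\Pi(\eps/V)$ is harmonic for $\sigma_{\rm in}$. Moreover
\[
\|\sigma_{\rm in}-\sigma_\delta\|_{C^k(T')}=\OO(\delta^N),
\]
and $\sigma_{\rm in}-\sigma_\delta=\OO(\delta^N)$ with all derivatives where $r\ge c_2\delta$.
\end{proposition}

We prove this in Section \ref{secinner}. We need two more lemmas, proved in Section \ref{lemmas}. The first one joins the inner solution to an outer one.

\begin{lemma}\label{div}
Let $A'\Subset A\subset\C$ be annuli, and let $(s,v)$ be the coordinates of $S^1\times A$. Let $F=F^1+iF^2$ be smooth and supported in $S^1\times A'$, with $\int F=0$ and $\im\int\bar vF=0$. Then there is a smooth symmetric tensor $\tau$ with compact support in $S^1\times A$ such that
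\[
\partial_i(\tau^{ij}\partial_jv)=F,\qquad\|\tau\|_{C^k}\le C\|F\|_{C^{k+2}} .
\]
\end{lemma}

\begin{lemma}\label{nondeg}
{\rm(a)} Let $u$ be a smooth harmonic map on $(M,g)$. Suppose that an open subset of $M$ has coordinates $(s,v)\in S^1\times D$, with $D$ a disk, in which $u$ is given by \eqref{gnom}. Then $u$ is a non-degenerate harmonic map for metrics arbitrarily $C^\infty$-close to $g$.

{\rm(b)} If $u$ is non-degenerate for $g$, then every smooth metric sufficiently $C^{1,\alpha}$-close to $g$ has a non-degenerate harmonic map $C^{2,\alpha}$-close to $u$.
\end{lemma}

\subsection{Proof of Theorem \ref{conc}}
On the shell $\mathcal S=\{c_1\delta<|V|<2c_1\delta\}$ around each $\gamma_j$ we have two exact solutions $(\hat\sigma,v)$ of $\partial_i(\hat\sigma^{ij}\partial_jv)=0$. The inner one is the solution of Proposition \ref{inner}, written in the chart \eqref{gnom}; for it $v=w/(1-\eps^2|w|^2)$. The outer one is $(\sigma_\delta,w)$, which is defined on all of $M\setminus(\gamma_1\cup\gamma_2)$. They differ by $\OO(\delta^N)$ on $\mathcal S$.

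We interpolate between the two pairs with a cut-off function of $|V|/\delta$ which varies only in the middle of the shell. The resulting pair $(\hat\sigma,v)$ has an error
\[
F=\partial_i(\hat\sigma^{ij}\partial_jv)=\OO(\delta^N),
\]
with compact support in $\mathcal S$.

By the divergence theorem, $\int_{\mathcal S} F$ and $\im\int_{\mathcal S}\bar vF$ are differences of fluxes through the two boundary tori. The outer fluxes vanish by \eqref{flux}. The inner ones vanish by \eqref{current2}, because \eqref{current} holds in the whole solid torus $T'$.

Now $(s,\delta v)$ are coordinates near the support of $F$, with $\delta v$ in a fixed annulus, and passing to them costs only fixed powers of $\delta$. Lemma \ref{div} gives a density $\tau$ supported in $\mathcal S$ with
\[
\partial_i\big((\hat\sigma-\tau)^{ij}\partial_jv\big)=0,\qquad \|\tau\|_{C^k}=\OO(\delta^N).
\]

We define $(\sigma,u)$ to be $(\sigma_{\rm in},\Pi(\eps/V))$ in the two solid tori $\{|V|\le c_1\delta\}$. In the rest of $M$ we define $u$ by \eqref{gnom} and put $\sigma=(1+4\eps^2|v|^2)(\hat\sigma-\tau)$. Then $\sigma$ and $u$ are smooth and satisfy \eqref{current} on $M$. Moreover
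\[
\|\sigma-\sigma_\delta\|_{C^k(M)}\le C\Lambda^{C'}\delta^N,
\]
with $C'$ independent of $N$. We fix $N>2C'$. For small $\delta$ the density $\sigma$ defines a metric for which $u$ is harmonic, and this metric tends to $g$ in $C^k$ as $\delta\to0$.

Near each curve the energy density is $2\eps^2|\nabla V|^2/(\eps^2+|V|^2)^2$, with $V=z/a+\OO(\varrho^2)$. Its integral over a normal disk $\{r\le\eps^{1/2}\}$ is $4\pi+o(1)$. The energy outside the two tubes formed by these disks is $\OO(\eps)$. So the energy measures converge to $8\pi\mathcal H^1|_\gamma$.

Lemma \ref{nondeg}(a), applied inside a shell, makes $u$ non-degenerate by a further arbitrarily small change of the metric. Finally, $k$ is arbitrary and the change in Lemma \ref{limit} is arbitrarily small, so a diagonal argument completes the proof. \qed

\subsection{Proof of Theorem \ref{main}}
We use the following result, proved in Appendix \ref{app}.

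\begin{proposition}\label{geod}
Suppose that $g$ has a non-hyperbolic closed geodesic. Then for all $k$ and $\ell_0$ there are smooth metrics, arbitrarily $C^k$-close to $g$, with an admissible closed geodesic of length greater than $\ell_0$.
\end{proposition}

Let $\mathcal U_m$ be the set of smooth metrics which have a non-degenerate harmonic map with energy greater than $m$. It is open by Lemma \ref{nondeg}(b). Its boundary is therefore closed and nowhere dense, and the complement $\mathcal G$ of $\bigcup_{m\in\mathbb N}\partial\mathcal U_m$ is residual.

If $g$ has a non-hyperbolic closed geodesic, Proposition \ref{geod} and Theorem \ref{conc} show that $g\in\overline{\mathcal U_m}$ for all $m$. If also $g\in\mathcal G$, then $g\in\mathcal U_m$ for all $m$. \qed

\subsection{Proof of Corollary \ref{cor}}
In cases (i) and (ii) a non-hyperbolic closed geodesic always exists, see \cite{BTZ}. We recall the reason. By Bott's formula \cite{Bott}, a hyperbolic geodesic satisfies $\operatorname{ind}\gamma^m=m\operatorname{ind}\gamma$.

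In case (i), a shortest non-contractible loop has index $0$, while its high iterates have positive index because $\Ric>0$. In case (ii), normalize the sectional curvatures to lie in $[K_0,1]$ with $K_0>1/4$. Min-max gives a closed geodesic of index at most $2$, and its length is at least $2\pi$ by Klingenberg's injectivity radius estimate. Comparison then gives $\operatorname{ind}\gamma^m\ge2(2m\sqrt{K_0}-1)>2m$ for large $m$. So Theorem \ref{main} applies in both cases.

In the last statement, openness is Lemma \ref{nondeg}(b). For density, take any closed geodesic and make it embedded as in Step 1 of Appendix \ref{app}. Apply (C2) with
\[
\psi=-\tfrac12\chi(r/t)B(z,z),\qquad B=\mathrm{Id}-R .
\]
Then $\|\psi\|_{C^{1,\alpha}}=O(t^{1-\alpha})$. In the new metric all normal Jacobi fields along the geodesic are bounded, so the geodesic is not hyperbolic. Hence this metric lies in $\overline{\mathcal U_1}$. \qed

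\section{Proof of Proposition \ref{inner}}\label{secinner}

By \eqref{L}, inverting $\mathsf L$ amounts to solving two Cauchy--Riemann equations. We use the following weighted estimate, proved in Section \ref{lemmas}.

\begin{lemma}\label{cauchy}
Let $\nu\in\mathbb Z+\frac12$ with $\nu\ge-\frac52$, and let $G=\OO(\Theta\varrho^{\nu-1})$ be supported in $\{r\le1\}$. If $\nu<-1$, assume that $\int_\C G\,dA=0$ for all $s$. If $\nu=-\frac52$, assume also that $\int_\C\bar zG\,dA=\OO(\Theta)$. Then $\partial_zH=G$ has a smooth solution $H=\OO(\Theta\varrho^\nu)$ in $\{r\le1\}$. It is given by a linear operator which is independent of $s$ and equivariant under rotations.
\end{lemma}

By equivariance the solution is compatible with the holonomy. Conjugating, we get the corresponding statement for $\partial_{\bar z}$.

\subsection{Improving the approximation}
A map $\Pi(\eps/V)$ is harmonic for the metric $e^{2\psi}g_\delta$ if and only if
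\[
f(V,\psi):=P(V)+\langle\nabla\psi,\nabla V\rangle=0 .
\]
We claim that for $d=\frac12,\frac32,\dots,k+\frac52$ there are
\[
V=V_0+\OO(\delta^N\varrho^{5/2}),\qquad \psi=\chi_\delta\re(\bar bz),\qquad b=b(s)=\OO(\delta^N),
\]
with $V=V_0$ for $r\ge2c_2\delta$, such that
\begin{equation}\label{induct}
f=f(V,\psi)=\OO(\delta^N\varrho^d)\quad\text{in }T.
\end{equation}
For $N$ large, any such $V$ is so close to $V_0$ that $\eps^2+|V|^2\asymp\varrho^2$ and $(s,V)$ are coordinates.

For $d=\frac12$ we take $V=V_0$ and $\psi=0$. Then \eqref{induct} follows from Lemma \ref{error}, since $\eps^2\varrho^{-1}\le\eps^{1/2}\varrho^{1/2}$.

Suppose now that \eqref{induct} holds for some $d$. If $d>2$, put $b_1=0$. If $d<2$, define the section $b_1(s)$ by
\[
\int_\C\chi_\delta\,\frac{f+b_1/a}{\omega^2}\,dA=0 .
\]
In this case $\int\varrho^{d-4}dA\le C\eps^{d-2}$ and $\int\chi_\delta\,\omega^{-2}dA\asymp\eps^{-2}$. Hence $b_1=\OO(\delta^N\eps^d)$, and in particular $b_1=\OO(\delta^N\varrho^d)$.

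We apply Lemma \ref{cauchy} with $\nu=d-3$ to
\[
G=-\chi_\delta\,\frac{f+b_1/a}{4\omega^2}.
\]
When $d=\frac12$ the second moment condition holds by Lemma \ref{error}, because the term with $b_1$ is radial and does not contribute to $\int\bar zG$. We obtain $H=\OO(\delta^N\varrho^{d-3})$ with $\partial_zH=G$. A second application, with $\nu=d+2$, gives $\phi=\OO(\delta^N\varrho^{d+2})$ with $\partial_{\bar z}\phi=\chi(2r)\,\omega^2H$. By \eqref{L},
\[
\mathsf L\phi=-\chi_\delta\,(f+b_1/a)\quad\text{in }T .
\]

We replace $V$ by $V+\chi_\delta\phi$ and $b$ by $b+b_1$. Where $\chi_\delta=1$ we have
\[
\langle\nabla\re(\bar b_1z),\nabla(V+\phi)\rangle=\frac{b_1}a+\OO(\delta^N\varrho^{d+1}),\qquad
\langle\nabla\psi,\nabla\phi\rangle=\OO(\delta^N\varrho^{d+1}).
\]
Together with \eqref{lin}, this shows that the new error is $\OO(\delta^N\varrho^{d+1})$ there. In the rest of $T$ the new error is $\OO(\delta^N)$ and $r\ge c_2\delta$, so the same bound holds. This proves the claim.

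\subsection{Removing the error}
Let $V,\psi$ be given by the claim for $d=k+\frac52$. We use the coordinates $(s,y)$ with $y=V$. We have $V=\OO(\varrho)$, the matrix $\nabla_zV$ has a bounded inverse, and $\omega_0:=\eps^2+|y|^2\asymp\varrho^2$. So the symbol $\OO$ has the same meaning in both coordinate systems.

For a symmetric density $\tau$ let
\[
\mathcal P_\tau=\partial_i(\tau^{ij}\partial_jV)-\frac{2\bar V}{\eps^2+|V|^2}\,\tau^{ij}\partial_iV\partial_jV .
\]
The density of $e^{2\psi}g_\delta$ is $\sigma'=e^\psi\sigma_\delta$, and $\mathcal P_{\sigma'}=\OO(\delta^N\varrho^d)$ by \eqref{induct}.

Given a complex function $S$, let $\tau$ be the real symmetric density with
\[
\tau(dy,dy)=S,\qquad\tau(dy,d\bar y)=0,\qquad\tau(ds,\cdot)=0 .
\]
Then
\[
\mathcal P_\tau=\partial_yS-\frac{2\bar y}{\omega_0}S=\omega_0^2\,\partial_y(\omega_0^{-2}S).
\]
We apply Lemma \ref{cauchy} in the variable $y$, with $\nu=d-3>0$, to the function $-\chi(|y|/(2c_1\delta))\,\omega_0^{-2}\mathcal P_{\sigma'}$. This gives $S=\OO(\delta^N\varrho^{d+1})$ with $\mathcal P_{\sigma'+\tau}=0$ on $T'$.

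The components of $\tau$ in the coordinates $(s,z)$ are also $\OO(\delta^N\varrho^{d+1})$. Since $d+1>k$, their $C^k$ norms are $\OO(\delta^N)$. All derivatives of $\psi$ are $\OO(\delta^N)$ as well. Thus $\sigma_{\rm in}=\sigma'+\tau$ has the required properties. \qed

\section{Proof of Proposition \ref{balance}}\label{secbal}

\subsection{Conservation laws}
The following identities reflect the invariance of the energy under rotations of $S^2$. First, for every section $a$ without zeros,
\begin{equation}\label{id1}
\im\int\bar a\,\LL a\,ds=0,\qquad \im\int\bar a\,\NN(a)\,ds=0 .
\end{equation}
Indeed, let $J=\im(\bar aa')$. Then $\im(\bar a\LL a)=J'$ and $\im(\bar aa'^2/a)=2J(\log|a|)'$. Hence $\im(\bar a\NN(a))=\frac12\big((1+\log|a|)J\big)'$.

Next, the flux $\im\int_\Sigma\bar w\partial_\nu w$ does not depend on the torus $\Sigma$ around $\gamma_j$, since $w$ is harmonic. We compute it on $\{r=\mathrm{const}\}$, where the area element is $r(1+O(r^2))\,d\theta\,ds$, and let $r\to0$.

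In \eqref{exp}, the product of the conjugate of $a/z$ with $\partial_r(a/z)$ is real. The only other terms that contribute in the limit are the products of $a/z$ with the other term of angular mode $e^{-i\theta}$. They give
\[
2\pi\int\Big[2\im\Big(\bar a_j\big(\beta_j-\tfrac12\LL a_j\log r\big)\Big)-\tfrac12\im(\bar a_j\LL a_j)\Big]ds .
\]
By \eqref{id1} we conclude that
\begin{equation}\label{id2}
\im\int_\Sigma\bar w\,\partial_\nu w=4\pi\Phi_j,\qquad \Phi_j:=\im\int_{\gamma_j}\bar a_j\beta_j\,ds .
\end{equation}
The divergence theorem on $M$ gives $\Phi_1+\Phi_2=0$.

\subsection{Solving the system}
For the moment we allow $\mu$ to be complex. Let $x=(a_1,a_2,\mu)$ and $F_\delta(x)=\mu\delta^2(e_1,e_2)$. By \eqref{beta} and \eqref{ej},
\[
F_\delta=F_0+\delta F_1,\qquad F_0(x)=\Big(\LL a_1-\mu\frac{a_2}{\bar Y^2},\ \LL a_2-\mu\frac{a_1}{Y^2}\Big),
\]
where in $F_0$ the operator $\LL$ is that of $(\gamma,g)$.

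Consider a set of $x$ which is bounded in every $C^m$ and on which $|a_j|\ge c>0$. On such a set $F_1$ is bounded in every $C^m$, and
\[
\|F_1(x)-F_1(x')\|_{C^m}\le C\|x-x'\|_{C^{m'}},
\]
uniformly in $\delta$. The loss of derivatives is harmless, since we iterate only finitely many times.

By \eqref{limiteq}, $F_0$ vanishes at $x_0=(a_0,\bar a_0,\mu_0)$. The operator $F_0(\cdot,\cdot,\mu_0)$ is complex linear, elliptic and self-adjoint. If $(a_1,a_2)$ is in its kernel, then $a_1+\bar a_2$ and $i(a_1-\bar a_2)$ solve \eqref{limiteq}. By Lemma \ref{limit}, the kernel is therefore $\C\cdot(a_0,\bar a_0)$.

The $L^2$ product of $\partial_\mu F_0(x_0)$ with $(a_0,\bar a_0)$ is $-2I_0\ne0$. Hence $DF_0(x_0)$ has a right inverse $\mathcal T$ which is bounded in every $C^m$. We define $x_{n+1}=x_n-\mathcal TF_\delta(x_n)$. Then
\begin{align*}
F_\delta(x_{n+1})={}&F_0(x_{n+1})-F_0(x_n)-DF_0(x_0)(x_{n+1}-x_n)\\
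&+\delta\big(F_1(x_{n+1})-F_1(x_n)\big).
\end{align*}
By induction, $x_n-x_0=O(\delta)$ and $F_\delta(x_n)=O(\delta^{n+1})$ in every $C^m$. We take $x=x_{N+1}$.

We now show that $\mu$ is almost real. Pairing $F_\delta(x)$ with $(a_1,a_2)$ we get
\[
\sum_j\int_{\gamma_j}\bar a_j\LL a_j+\mu\,\delta^2\sum_j\int_{\gamma_j}\bar a_j\big(\beta_j-\NN(a_j)\big)=O(\delta^{N+2}).
\]
Both sums are real, by \eqref{id1} and $\Phi_1+\Phi_2=0$. The coefficient of $\mu$ is $-2I_0+O(\delta)$. Hence $\im\mu=O(\delta^{N+2})$. After replacing $\mu$ by its real part we still have $e_j=O(\delta^N)$.

It remains to make the fluxes vanish exactly. By \eqref{id1}, $\Phi_1=\im\int\bar a_1e_1=O(\delta^N)$. If we replace $a_1$ by $e^{it}a_1$, then $\Phi_1$ changes by $\im((e^{-it}-1)Z)$, where $Z$ is the contribution of $a_2$ to $\int\bar a_1\beta_1$. By \eqref{beta},
\[
\delta^2Z=O(1),\qquad \delta^2\re Z=-I_0+O(\delta).
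\]
So there is $t=O(\delta^{N+2})$ for which $\Phi_1=0$, and then also $\Phi_2=0$. This rotation changes $e_j$ by $O(\delta^N)$. Now \eqref{flux} follows from \eqref{id2} and Lemma \ref{dipole}. \qed

\section{Proofs of the lemmas}\label{lemmas}

\subsection{Proof of Lemma \ref{dipole}}
Consider finite sums of terms $r^de^{ij\theta}\log^lr$. On these sums $\Delta_z$ has a right inverse which preserves $j$ and raises the degree $d$ by two. So we can solve $\Delta_g(a/z+S_1+S_2+\cdots)=0$ formally, with $S_d$ of degree $d$. The coefficients of $S_d$ are linear differential expressions in $a$. By \eqref{D0} we may take
\[
S_1=-\frac12(\LL a)\,\bar z\log r+\frac{\tilde qa}8\,\frac{\bar z^2}z .
\]

Let $S$ be the sum of the terms up to degree $n$, cut off at a fixed radius. Then $\Delta_gS$ extends to a $C^{n-2}$ function on $M$. The flux of $S$ through $\{r=\mathrm{const}\}$ tends to zero with $r$, so this function has integral zero. Let $U$ solve $\Delta_gU=\Delta_gS$ on $M$, and let $W[a]=S-U$, normalized to have mean zero.

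The function $W[a]$ does not depend on $n$, because bounded harmonic functions on $M\setminus\gamma$ are constant. Expanding $U$ to first order in $z$ gives \eqref{exp}. Each of the stated bounds follows from Schauder estimates for $U$, with $n$ large enough. \qed

\subsection{Proof of Lemma \ref{limit}}
Every pair $(q_1,Y_1)$ close to $(q,Y)$ is realized by a metric close to $g$. To see this, apply (C2) with the symmetric form $B$ determined by
\[
BY_1=-Y_1''-RY_1,\qquad\tr B=2(q_1-q).
\]
So we may perturb $q$ and $Y$ freely.

The real linear operator $A_\mu a=-\LL a+\mu\bar a/\bar Y^2$ is self-adjoint for the product $\re\int a\bar b$. Adding a small constant to $q$, we assume that $A_0$ is invertible. For $a=iYf$ with $f$ real, the second term contributes $-\mu\int f^2$ to the quadratic form. So the number of negative eigenvalues of $A_\mu$ tends to infinity with $\mu$, and $A_\mu$ has a kernel for some $\mu>0$.

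\emph{Simplicity.} Suppose that the kernel contains an orthonormal pair $a,b$. We claim that for some real function $\eta$ the form $\int\eta|\cdot|^2$ is not a multiple of the squared $L^2$ norm on the kernel. Otherwise $|a|=|b|$ and $\re(a\bar b)=0$ everywhere, so $b=\pm ia\ne0$ on some interval. This is impossible, because $\mu\ne0$ and the second term of $A_\mu$ is antilinear.

Adding a small multiple of $\eta$ to $q$ therefore splits the zero eigenvalue. Adding a small constant then brings one of the new eigenvalues back to zero, with lower multiplicity. After finitely many steps the kernel is one-dimensional.

\emph{Transversality.} The simple eigenvalue $\lambda(\mu)$ through zero is analytic, and $\lambda'=\re\int a^2/Y^2$ for a normalized eigensection $a$. It is not identically zero: since $A_0$ is invertible, $A_\mu$ is invertible outside a discrete set of $\mu$. We choose a nearby $\mu_0$ with $\lambda'(\mu_0)\ne0$ and add $\lambda(\mu_0)$ to $q$. This gives \eqref{trans}.

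\emph{Removing the zeros.} The zeros $s_l$ of $a$ are simple, hence finitely many. Near $s_l$ let $b_l$ be a local solution of \eqref{limiteq} with $b_l(s_l)=ia'(s_l)$. Put
\[
a_0=a+t\sum_l\eta_lb_l,
\]
where $\eta_l$ is a cut-off function with small support, equal to $1$ near $s_l$. The map $(s,t)\mapsto a_0(s)$ is a local diffeomorphism at $(s_l,0)$. So $a_0$ has no zeros for small $t\neq0$.

The section $a_0$ solves \eqref{limiteq} up to an error $O(t)$, supported where $|a|\ge c>0$. We absorb this error by changing the coefficient $\bar Y^{-2}$ by $O(t)$. For small $t$ the kernel is still one-dimensional and \eqref{trans} still holds. \qed

\subsection{Proof of Lemma \ref{error}}
The function $V_*$ is holomorphic in $z$, and $\phi:=V_0-V_*=\OO(\varrho^3)$. Hence $\Delta_gV_0=\OO(\varrho)$ and $\langle\nabla V_0,\nabla V_0\rangle=\OO(\varrho^2)$. This gives the first estimate for $r\le2\eps$. For $r\ge2\eps$ it follows from \eqref{P2}, because there $1/V_0=w$ is harmonic.

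Let $r_*=\eps^{1/2}$. By the first estimate, the region $r>r_*$ contributes $\OO(\eps)$ to the integral. For $r\le r_*$, the holomorphy of $V_*$ and \eqref{lin} give
\[
P(V_0)=P(z/a)+\mathsf L\phi+\OO(\varrho^2).
\]
The last term contributes $\OO(r_*)$. In the other two, only the angular mode $e^{i\theta}$ contributes.

By \eqref{L}, Stokes' theorem and \eqref{1w},
\begin{align*}
\int_{r<r_*}\frac{\bar z\,\mathsf L\phi}{\omega^2}\,dA&=2\int_{r=r_*}\frac{\bar z^2\,\partial_{\bar z}\phi}{\omega^2}\,d\theta\\
&=-\frac{4\pi}{a^2}\Big(\beta-\frac12\LL a\log r_*-\frac14\LL a\Big)+\OO(r_*^{1/2}).
\end{align*}

Put $\lambda=\eps|a|$. By \eqref{P2}, \eqref{D0} and \eqref{Q}, the mode $e^{i\theta}$ of $P(z/a)$ is
\[
-\frac{\LL a}{a^2}\,z+\frac{2\lambda^2z}{\omega}\Big(\frac{a'^2}{a^3}-\frac\kappa{3a}\Big)+\OO(\varrho^2).
\]
Moreover
\[
\int_{r<r_*}\frac{r^2}{\omega^2}\,dA=2\pi\log\frac{r_*}\lambda-\pi+\OO(\eps),\qquad
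\int_{r<r_*}\frac{\lambda^2r^2}{\omega^3}\,dA=\frac\pi2+\OO(\eps).
\]
When we add the contributions, the terms with $\log r_*$ cancel and we obtain
\[
-\frac{4\pi}{a^2}\Big(\beta-\frac{1+\log\lambda}2\,\LL a-\frac{a'^2}{4a}+\frac{\kappa a}{12}\Big)+\OO(\eps^{1/4}).
\]
Since $\log\lambda=-\Lambda+\log|a|$, the expression in parentheses is $e$. \qed

\medskip
The constants can be checked on the Hopf fibration of the round $S^3$. There $w=e^{i(s-\theta)}\cot r$ and $a=e^{is}$, so $\LL a=0$ and $\beta=-a/3=\NN(a)$.

\subsection{Proof of Lemma \ref{div}}
Let Greek indices refer to $v=v^1+iv^2$. The equation is
\[
\partial_s\tau^{\alpha s}+\partial_\beta\tau^{\alpha\beta}=F^\alpha .
\]
Let $F_0$ be the average of $F$ in $s$. We take $\tau^{ss}=0$ and $\tau^{\alpha s}=\int_0^s(F-F_0)^\alpha$, which is periodic. It remains to solve $\partial_\beta\tau^{\alpha\beta}=F_0^\alpha$ in $A$.

By Bogovski\u\i's theorem \cite{Bog}, a smooth function with compact support and integral zero in a connected open set is the divergence of a smooth field with compact support. The field depends linearly on the function, with estimates in H\"older norms without loss of derivatives. This gives a matrix $\tau_0$, not necessarily symmetric, with $\partial_\beta\tau_0^{\alpha\beta}=F_0^\alpha$.

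Integrating by parts, $\int(\tau_0^{12}-\tau_0^{21})=\im\int\bar vF_0=0$. So $\tau_0^{12}-\tau_0^{21}=\operatorname{div}X$ for a field $X$ with compact support. The matrix
\[
\tau^{\alpha1}=\tau_0^{\alpha1}+\partial_2X^\alpha,\qquad\tau^{\alpha2}=\tau_0^{\alpha2}-\partial_1X^\alpha
\]
is symmetric and has the same divergence as $\tau_0$. \qed

\subsection{Proof of Lemma \ref{nondeg}}
(a) In the given coordinates, $u$ is harmonic if and only if $\partial_s\hat\sigma^{\alpha s}+\partial_\beta\hat\sigma^{\alpha\beta}=0$. So we may add to $\hat\sigma^{\alpha\beta}$ any small symmetric matrix with compact support and zero average in $s$, and compensate in $\hat\sigma^{\alpha s}$. In this way we arrange that, for all $v$ in a smaller disk $D'$, the matrices $\sigma^{\alpha\beta}(s,v)$, $s\in S^1$, span the space of symmetric $2\times2$ matrices.

Next let $\sigma_t=\sigma+t\eta\,\partial_s\otimes\partial_s$, where $\eta\ge0$ has compact support and is positive on $S^1\times D'$. Since $\partial_su=0$, the map $u$ is harmonic for every $\sigma_t$, and its second variation is
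\[
Q_t(\xi)=Q_0(\xi)+t\int\eta\,|\partial_s\xi|^2 .
\]
With respect to a fixed $L^2$ product, the eigenvalues and eigensections of $Q_t$ can be chosen analytic in $t$ \cite[Chapter VII]{Kato}. For small $t>0$, the kernel is spanned by the branches whose eigenvalue vanishes identically. Differentiating such an eigenvalue gives $\int\eta|\partial_s\xi|^2=0$. Thus on $S^1\times D'$ every Jacobi field has the form $\xi=X\circ u$, where $X$ is a vector field on an open subset of $S^2$.

Since $u$ is harmonic, the Jacobi equation for $X\circ u$ reduces to
\[
\sigma^{\alpha\beta}(s,v)\,(\mathrm{Lie}_X\nabla)(\partial_\alpha,\partial_\beta)=0,
\]
where $\nabla$ is the Levi-Civita connection of $S^2$. By the spanning property, $X$ preserves $\nabla$. It then preserves the Ricci tensor, which is the metric. So $\xi=e\times u$ on $S^1\times D'$ for some $e\in\R^3$. By unique continuation \cite{Ar}, this holds on all of $M$.

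(b) Let $u_\xi=(u+\xi)/|u+\xi|$, where $\xi\in C^{2,\alpha}$ is tangent along $u$ and $L^2$-orthogonal to the rotations. For a metric $g'$ near $g$, consider the equation
\[
\Delta_{g'}u_\xi+|\nabla u_\xi|^2_{g'}u_\xi=e\times u_\xi
\]
for the unknowns $\xi$ and $e\in\R^3$. By non-degeneracy its linearization at $g'=g$, $(\xi,e)=0$ is invertible, so the implicit function theorem gives a solution.

Multiply the equation by $e\times u_\xi$ and integrate. The left-hand side gives zero, because the energy is invariant under rotations. Hence $e\times u_\xi=0$, and $u_\xi$ is harmonic. It is smooth by elliptic regularity. It is non-degenerate because the nullity is upper semicontinuous. \qed

\subsection{Proof of Lemma \ref{cauchy}}
We put $H(z)=\frac1\pi\int K(z,\xi)G(\xi)\,dA(\xi)$, where
\[
K(z,\xi)=\frac1{\bar z-\bar\xi}+\mathbf 1_{\{|\xi|>\eps\}}\sum_{0\le j<\nu}\frac{\bar z^j}{\bar\xi^{j+1}} .
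\]
Then $\partial_zH=G$. It is enough to bound $|H|$. Indeed, the operator commutes with $\partial_s$, and the derivatives in $z$ are then bounded by interior estimates on disks of radius $\varrho/2$. We normalize so that $|G|\le\varrho^{\nu-1}$.

Let $\nu>-1$, and write $\varrho=\varrho(z)$. On $\{|\xi|\le2\varrho\}$ each term of $K$ contributes at most $C\varrho^\nu$. On $\{|\xi|>2\varrho\}$ we have $|K|\le C|z|^n/|\xi|^{n+1}$ with $n=\nu+\frac12$, and the contribution is again at most $C\varrho^\nu$.

Let $\nu<-1$, so that the sum is empty. For $|z|\le\eps$ we get $|H|\le C\eps^\nu$ directly. For $|z|>\eps$ we subtract $1/\bar z$ from $K$, and also $\bar\xi/\bar z^2$ if $\nu=-\frac52$. By the moment conditions, this changes $H$ only when $\nu=-\frac52$, and then by an admissible term $\OO(\Theta\varrho^{-2})$. The new kernel is
\[
\frac{(\bar\xi/\bar z)^n}{\bar z-\bar\xi},\qquad n=-\nu-\tfrac12 .
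\]
Its contribution is at most
\[
|z|^{-n}\int_\C|\xi|^{-3/2}|z-\xi|^{-1}\,dA(\xi)=C|z|^\nu,
\]
which completes the proof. \qed

\appendix
\section{Construction of admissible geodesics}\label{app}

We prove Proposition \ref{geod}. Let $\gamma$ be a prime non-hyperbolic closed geodesic, of length $\ell$. All changes of the metric in Steps 1--3 are arbitrarily small in $C^\infty$.

\medskip\noindent\emph{Step 1. An embedded geodesic which is robustly non-hyperbolic.}
Let $\lambda_i(\vartheta)$ be the eigenvalues of $-\nabla_s^2-R$ on complexified normal fields with $Z(s+\ell)=e^{i\vartheta}Z(s)$. They are continuous in $\vartheta$. One of them vanishes at $\vartheta$ exactly when $e^{i\vartheta}$ is an eigenvalue of the Poincar\'e map. So some $\lambda_i$ has a zero, and it has at most four zeros modulo $2\pi$.

By (C2) we may add $t\eta(s)\mathrm{Id}$ to $R$, where $\eta\ge0$ is non-zero and supported in an arc without self-intersections. The eigenvalues are strictly decreasing in $t$. For a suitable small $t$, the function $\lambda_i$ takes both signs. This property is open and implies that $\gamma$ is not hyperbolic.

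The self-intersections of $\gamma$ are finitely many, and the arcs through each of them have distinct tangent lines. Since $\dim M=3$, we can replace these short arcs by nearby disjoint geodesic arcs, and interpolate. The new curve is embedded. Its curvature is arbitrarily small and is supported in fixed arcs away from the crossings. By (C1), it is a geodesic of a nearby metric.

\medskip\noindent\emph{Step 2. A simple resonance.}
By (C2) we may assume that, in a parallel frame, $R(s)$ is real analytic and the matrices $R(s)$ have no common eigenvector. We claim that the map from $R$ to the Poincar\'e map in $\mathrm{Sp}(4,\R)$ is then a submersion; compare \cite{KT}.

Its derivative in the direction $B$ is given by the quadratic form $\int_0^\ell B(J,J)\,ds$ on the space of normal Jacobi fields $J$. Let $J_1,\dots,J_4$ be a basis of this space. If these forms do not span, there is a symmetric matrix $(t^{ij})\neq0$ such that $\sum t^{ij}J_iJ_j^T\equiv0$. Put
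\[
X=\sum t^{ij}J_i'J_j^T,\qquad X_1=\sum t^{ij}J_i'(J_j')^T .
\]
Differentiating, we find $X+X^T=0$ and $X'=X_1$. As $X_1$ is symmetric, it vanishes. Then $0=X_1'=RX-XR$. Since $X$ is constant and antisymmetric and $R$ is not always scalar, $X=0$. These identities force $t^{ij}=0$, a contradiction.

Finitely many analytic perturbations of $R$ therefore produce all nearby Poincar\'e maps. By Step 1, none of these maps is hyperbolic. Those with distinct eigenvalues are dense, and they split into a rotation and another $2\times2$ block. Perturbing the blocks, we arrange the following:
\begin{itemize}
\item two eigenvalues are $e^{\pm2\pi ip/n}$, where $p$ is odd and $n$ is a power of $2$ with $n>k+2$ and $n\ell>2\ell_0$;
\item the other two eigenvalues are not roots of unity.
\end{itemize}

The periodic Jacobi fields on the $n$-fold cover of $\gamma$ are then $Y_\zeta=\re(\zeta Z)$, $\zeta\in\C$, where $Z(s+\ell)=e^{2\pi ip/n}Z(s)$. The symplectic form is non-degenerate on this plane. So $\im\langle Z',\bar Z\rangle\ne0$, and $Z$ has no zeros.

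We claim that $Y_\zeta$ has no zeros unless $\zeta$ lies on one of finitely many lines. It suffices to show that the analytic function $\det(\re Z,\im Z)$ does not vanish identically. If it did, then locally $Z=fe$, with $e$ a real unit vector and $\im(f'\bar f)\ne0$. The component of the Jacobi equation along $e^\perp$ is
\[
2f'\langle e',e^\perp\rangle+f\langle e''+Re,e^\perp\rangle=0 .
\]
Both real coefficients must vanish. Then $e$ is a parallel eigenvector of $R$, which we have excluded.

We fix $\varphi_0$ such that none of the numbers $ie^{i\varphi_0}$ and $(e^{2\pi ij/n}-1)e^{i\varphi_0}$, $0<j<n$, lies on these lines.

\medskip\noindent\emph{Step 3. A family of almost closed geodesics.}
Let $g_t$ be the metric given by (C2) with $B=t\,\mathrm{Id}$. Consider the $g_t$-length of the closed curves $\exp X$, where $X$ is a small normal field on the $n$-fold cover of $\gamma$. The Lyapunov--Schmidt reduction gives fields
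\[
X(\zeta,t)=Y_\zeta+O(|\zeta|^2+|t||\zeta|)
\]
and a smooth reduced length $\Psi(\zeta,t)$. The Euler--Lagrange operator at $X(\zeta,t)$ lies in the plane of the fields $Y_\zeta$, and it is a fixed linear function of $\nabla_\zeta\Psi$.

The deck transformations act on $\zeta$ by the $n$-th roots of unity and preserve $\Psi$. So the Taylor expansion of $\Psi$ in $\zeta$ has the form
\[
\Psi(\zeta,t)=\Psi_0(|\zeta|^2,t)+O(|\zeta|^n),\qquad \partial_1\Psi_0(0,t)=-ct+O(t^2),\quad c>0 .
\]
For small $\rho>0$ we choose $t=O(\rho^2)$ with $\partial_1\Psi_0(\rho^2,t)=0$. The curves $\gamma_\varphi=\exp X(\rho e^{i\varphi},t)$ then have curvature $\mathbf k=O(\rho^{n-1})$ for $g_t$, together with all derivatives in $s$ and $\varphi$.

\medskip\noindent\emph{Step 4. Conclusion.}
By the choice of $\varphi_0$, the $n$ strands of $\gamma_{\varphi_0}$ are at mutual distance at least $c\rho$. The curve is therefore embedded, and it has a tubular neighbourhood of radius $3c'\rho$. Its normal bundle is orientable, because $n$ is even, and its length exceeds $\ell_0$.

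Let $Y$ be the normal part of $\rho^{-1}\partial_\varphi\gamma_\varphi$ at $\varphi=\varphi_0$. It equals $Y_{ie^{i\varphi_0}}+O(\rho)$, so $|Y|\ge c>0$. By Step 3, it solves the Jacobi equation up to an error $O(\rho^{n-2})$.

We make two conformal changes in the tube, both cut off by $\chi(r/(c'\rho))$. The first uses $\psi=\langle\mathbf k,z\rangle$. By (C1) it makes $\gamma_{\varphi_0}$ a geodesic, and it changes $R$ by $O(\rho^{n-1})$. The second uses (C2), with a form $B=O(\rho^{n-2})$ such that $BY=-Y''-RY$. After it, $Y$ is a Jacobi field, and (H) holds.

Both functions $\psi$ have $C^k$ norm $O(\rho^{n-k})$, which tends to zero with $\rho$. This proves Proposition \ref{geod}. \qed

\end{document}
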